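# Morse inequalities for the area functional in all dimensions and for all metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Marques, Montezuma and Neves proved the strong Morse inequalities for the area functional on a closed manifold $M^{n+1}$, assuming that $3\le n+1\le 7$ and that the metric is bumpy. We remove both assumptions, counting degenerate and singular minimal hypersurfaces by their local type numbers. We compute these numbers for smooth boundaries, and we show that higher multiplicity can contribute only on stable components that are degenerate or singular. In particular, if $\mathrm{Ric}>0$, every width is realized with multiplicity one, in every dimension $n+1\ge3$.

## 1. Introduction

Let $(M^{n+1},g)$ be closed and connected, with $n\ge2$. Let $\mathcal Z^a$ be the space of mod 2 boundaries of mass $<a$, with the $\mathbf F$-topology. Let $b_j(a)$ be its singular Betti numbers over a fixed field.

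### Previous results

Marques, Montezuma and Neves [MMN] proved
$$\sum_{j\le k}(-1)^{k-j}c_j(a)\ \ge\ \sum_{j\le k}(-1)^{k-j}b_j(a)\tag{1}$$
for bumpy $g$ and $n+1\le7$. There $c_j(a)$ counts the smooth minimal boundaries of index $j$ and area $<a$. Their proof rests on Zhou's multiplicity one theorem [Z2], and they list multiplicity one in higher dimensions as open. The recent Allen–Cahn version of that theorem [L+] also needs $n+1\le7$.

Li and Wang [LW] showed that for generic metrics in dimension 8, all locally stable minimal hypersurfaces are smooth. This transfers generic min-max results to that dimension.

In arbitrary dimension, multiplicity one is known for one-parameter min-max when $\mathrm{Ric}>0$ (see [Z1, Be]). For the higher widths $\omega_k$, the best result I know is due to Y. Li [Li]: components of multiplicity at least 3 are stable, so $\mathrm{Ric}>0$ gives multiplicity at most 2. The case of multiplicity 2 is left open there.

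### Definitions

For a set $E$ of finite perimeter $P(E)$, let $\mu_E$ be its perimeter measure. Put
$$\tilde X=\{(E,\mu):\ \mu\ge\mu_E\text{ a finite measure on }M\},\qquad m(E,\mu)=\mu(M),$$
with the $L^1\times\text{weak}^*$ topology. Let $X$ be the quotient by $E\leftrightarrow M\setminus E$. The function $m$ is continuous and proper.

Throughout, $H_*$ is Čech homology with compact supports, and $H_j(U,\Omega)$ means $H_j(U,U\cap\Omega)$. Following Morse and Gromoll–Meyer [GM], define the *type numbers*
$$t_j(x)=\sup_U\ \inf_{U'\subset U}\ \operatorname{rank}\big(H_j(U',\Omega)\to H_j(U,\Omega)\big),\qquad \Omega=\{m<m(x)\},$$
where $U,U'$ are open neighbourhoods of $x$. From now on
$$c_j(a)=\sum_{x\in X,\ m(x)<a}t_j(x).$$

A *minimal cycle* is the weight $\mu=\sum\theta_i\,\mathcal H^n\llcorner\Sigma_i$ of a stationary integral varifold whose support is smooth and embedded outside a closed set of dimension $\le n-7$. Here the $\Sigma_i$ are the finitely many components of the regular part. A component is *singular* if it is not compact.

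Let $\lambda_1(\Sigma)\in[-\infty,\infty)$ be the infimum of the Rayleigh quotient of $-\mathcal L=-\Delta-|A_\Sigma|^2-\mathrm{Ric}(\nu,\nu)$ on scalar functions in $C_c^\infty(\Sigma)$. Call $\Sigma$ *exceptional* if $\lambda_1(\Sigma)=0$, or if $\lambda_1(\Sigma)>0$ and $\Sigma$ is singular. An exceptional component is stable, and so is its two-sided cover.

### New results

**Theorem.** *Let $n\ge2$ and let $g$ be any smooth metric. Let $x=(E,\mu)\in X$.*

**(a)** *If $t_j(x)\ne0$, then $\mu$ is a minimal cycle of index $\le j$.*

**(b)** *In that case each component either has multiplicity one and lies in $\partial E$, or has multiplicity at least two and is exceptional.*

**(c)** *Suppose $\mu=\mu_E$ and $\Sigma=\partial E$ is smooth and minimal. Then the $t_j(x)$ are the type numbers at $0$ of the Lyapunov–Schmidt reduction of area, a smooth function of $\operatorname{ind}\Sigma+\operatorname{nul}\Sigma$ variables. They vanish unless $\operatorname{ind}\Sigma\le j\le\operatorname{ind}\Sigma+\operatorname{nul}\Sigma$. If $\Sigma$ is nondegenerate, then $t_{\operatorname{ind}\Sigma}(x)=1$.*

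**(d)** *If $c_0(a),\dots,c_k(a)$ are finite, then so are $b_0(a),\dots,b_k(a)$, and (1) holds. This finiteness holds whenever there are only finitely many minimal cycles of mass $<a$ and index $\le k+1$.*

**Corollary 1.** *Let $g$ be bumpy, in any dimension. Then $c_j(a)$ is the number of smooth multiplicity one minimal boundaries of index $j$ and area $<a$, plus a term carried by singular minimal cycles of index $\le j$. That term vanishes if $n+1\le7$, and for generic $g$ if $n+1=8$. In these cases (1) holds over every field. In particular, the Theorem contains the closed case of [MMN].*

**Corollary 2.** *For every $n\ge2$, every metric and every $k\ge1$, the width $\omega_k$ is the mass of a minimal cycle of index $\le k$ whose components of multiplicity at least two are exceptional. If $\mathrm{Ric}>0$, then $\omega_k$ is the area of a multiplicity one minimal boundary of index $\le k$.*

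Corollary 2 settles the multiplicity 2 case left open in [Li]. Some exception in (b) is necessary, by the examples in [WZ].

I do not compute the type numbers of singular hypersurfaces beyond (a) and (b). Nor do I show that exceptional singular components are absent for generic metrics when $n+1\ge9$.

The proof does not use Pitts's regularity theorem or prescribed mean curvature min-max theory. Regularity comes from penalizing finitely many moments of $\mu$ (§4). Multiplicity is removed by a perturbation that rewards the separation of sheets (§5).

## 2. Tools

Write $\mu(w)=\int w\,d\mu$, and $y=(E_y,\mu_y)$ for points of $\tilde X$. Let $\|\cdot\|_*$ be the norm dual to $C^{3,1}(M)$. We regard $\tilde X$ as a subset of a normed space, with norm $\|\chi_E\|_{L^1}+\|\mu\|_*$. Closed bounded subsets of $\tilde X$ are compact. Since $\tilde X\to X$ is a double covering, all local arguments take place in $\tilde X$.

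### Regularity theory

For $w\in C^1(M)$ and a varifold $V$, put
$$\delta_wV(Y)=\int(w\operatorname{div}_TY+\nabla w\cdot Y)\,dV(p,T).$$
For smooth $w>0$, this is the first variation of area in the metric $w^{2/n}g$. We say $\mu$ is *$w$-minimal* in an open set $A$ if there it is the weight of an integral varifold with $\delta_wV=0$ and singular set of dimension $\le n-7$. The index is defined using ambient vector fields; it equals the index of the regular part [De].

We say $\mu$ has property $S_I(w,A)$ if, among any $I$ open sets with disjoint closures contained in $A$, there is one in which $\mu$ is $w$-minimal and stable. This holds if $\mu$ is $w$-minimal of index $<I$ in $A$. We use three standard facts.

**(R1)** Let $\mu_l\to\mu$, let $w_l\to w>0$ smoothly, and let $\mu_l$ satisfy $S_I(w_l,A)$. Along a subsequence, and outside a finite set $\mathcal Y\subset A$, the measure $\mu$ is $w$-minimal and the supports converge. Near a regular point of multiplicity $\theta$ outside $\mathcal Y$, the measure $\mu_l$ is a sum of $\theta$ ordered graphs that converge smoothly. If the $\mu_l$ are $w_l$-minimal of index $<I$ in $A$, then $\mu$ is $w$-minimal of index $<I$ in $A$, and the varifolds converge.

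**(R2)** If $w>0$ is smooth, $\delta_wV=0$, and $\|V\|$ satisfies $S_I(w,M)$, then $\|V\|$ is $w$-minimal and $V$ is the associated varifold.

These follow from Schoen–Simon [SS] as in [Sh, De]. Stability fails near fewer than $I$ points, small punctured balls about these points are stable, and the points are removable by [Wi].

**(R3)** Suppose $P(E)\le P(E')+Cr^{n+1}$ whenever $E\triangle E'$ lies in a small ball of radius $r$. Then $\partial E$ is $C^{1,\alpha}$ outside a closed set of dimension $\le n-7$. If such sets, with uniform constants, converge in $L^1$ to a smooth set, then their boundaries converge in $C^1$ [Bo, Ta].

### Homology

Over a field, $H_*$ has exact sequences and Mayer–Vietoris sequences for open sets. Čech homology commutes with decreasing intersections of compact sets.

We also use the Vietoris–Begle theorem [Sp, §6.9]. Suppose a surjection of compact metric spaces has fibres with zero reduced homology in degrees $<k$. Then it induces isomorphisms in degrees $<k$ and a surjection in degree $k$.

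Let $\Omega$ be open in a locally compact metric space. A compact set $A$ is *$k$-null* for $\Omega$ if every neighbourhood $U$ of $A$ contains a neighbourhood $U'$ such that $H_j(U',\Omega)\to H_j(U,\Omega)$ is zero for $j\le k$. A point $x$ is *$k$-essential* for a function $\Phi$ if it is not $k$-null for $\{\Phi<\Phi(x)\}$. For $\Phi=m$, this means that $t_j(x)\neq0$ for some $j\le k$.

**Lemma 1.** *A compact set of $k$-null points is $k$-null.*

*Proof.* By induction on $k$, all its compact subsets are $(k-1)$-null. Fix a neighbourhood $U$. Call a compact subset *good* if it has a neighbourhood $G\subset U$ with $H_k(G,\Omega)\to H_k(U,\Omega)$ zero. Finitely many good sets cover, so it suffices to show that the union of good sets $A_1,A_2$ is good.

Take such neighbourhoods $G_1,G_2$. Since $A_1\cap A_2$ is $(k-1)$-null, there are smaller ones with $H_{k-1}(G_1'\cap G_2',\Omega)\to H_{k-1}(G_1\cap G_2,\Omega)$ zero. By Mayer–Vietoris, the image of $H_k(G_1'\cup G_2',\Omega)$ in $H_k(G_1\cup G_2,\Omega)$ comes from $G_1$ and $G_2$. It therefore dies in $U$. ∎

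**Lemma 2.** *Let $\Phi$ and $\Theta\ge0$ be continuous on a locally compact metric space $U$, and put $\Omega_\sigma=\{\Phi<c+\sigma\Theta\}$. Suppose that for each $\sigma\in[0,s)$:*

- *the set $\operatorname{spt}\Theta\cap\{\Phi\le c+\sigma\Theta\}$ is compact;*
- *every point of $F_\sigma=\operatorname{spt}\Theta\cap\{\Phi=c+\sigma\Theta\}$ is $k$-null for $\Omega_\sigma$.*

*Then $H_j(U,\Omega_0)\to H_j(U,\Omega_s)$ is injective for $j\le k$.*

*Proof.* Let $\alpha$ be in the kernel. Let $\sigma_0$ be the infimum of those $\sigma$ for which $\alpha$ comes from $H_j(\Omega_\sigma,\Omega_0)$. Since supports are compact, $\sigma_0<s$.

By Lemma 1, $F_{\sigma_0}$ has a neighbourhood $G$ with $H_j(G,\Omega_{\sigma_0})\to H_j(U,\Omega_{\sigma_0})$ zero. By compactness, $\Omega_\sigma\subset\Omega_{\sigma_0}\cup G$ for $\sigma$ slightly above $\sigma_0$. By excision, $\alpha$ dies in $H_j(U,\Omega_{\sigma_0})$, so it comes from $H_j(\Omega_{\sigma_0},\Omega_0)$. Compactness of supports now forces $\sigma_0=0$, and $\alpha=0$. ∎

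Take $\Theta=1$ and $U=\{\Phi<b\}$, where $\Phi$ has compact sublevel sets below $b$. We obtain:
$$\text{no $k$-essential point has value in }[a,b)\ \Longrightarrow\ H_j(\{\Phi<b\},\{\Phi<a\})=0\ \text{ for } j\le k.\tag{2}$$

A *box* at $x\in\tilde X$ is a compact set $\mathcal B\ni x$ that is relatively open in $\{y:|(\mu_y-\mu_x)(\psi)|\le1\}$, for some finite list $\psi$ of smooth functions.

**Lemma 3.** *There are arbitrarily small boxes at $x$, and $\psi$ may be required to contain any given finite list.*

*Proof.* The set $\{E:\mu_E\le\mu_x\}$ is a compact abelian group under symmetric difference. Its characters separate points and take the values $\pm1$, so it is totally disconnected. Hence $x$ has arbitrarily small open neighbourhoods $G$ whose boundary misses $\{\mu_y=\mu_x\}$. By compactness, some $\psi$ satisfies $|(\mu_y-\mu_x)(\psi)|>1$ on $\partial G$. Add the given functions to $\psi$, and let $\mathcal B=G\cap\{|(\mu_y-\mu_x)(\psi)|\le1\}$. ∎

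## 3. Stationarity and index

**Lemma 4.** *Let $\Phi$ be continuous near $x$, and let $\mathcal D\subset C^1(M)$ be compact and convex. Suppose that, with $e=\mu_{y'}-\mu_y$,*
$$\Phi(y')-\Phi(y)\le\max_{w\in\mathcal D}e(w)+o(\|e\|_*)\qquad\text{as }y,y'\to x.$$
*If $x$ is $k$-essential for $\Phi$, then some varifold $V$ of weight $\mu_x$ satisfies $\delta_wV=0$ for some $w\in\mathcal D$. If $\Phi=m$ and $\mathcal D=\{1\}$, then $V$ can be taken of index $\le k$.*

*Proof.* Let $\hat X$ be the space of pairs $(E,W)$, where $W$ is a finite positive measure on the unit tangent bundle and
$$\int_E\operatorname{div}Y=\int Y\cdot\nu\,dW(p,\nu)\qquad\text{for all vector fields }Y.$$
These are generalized surfaces in the sense of L. C. Young. Diffeomorphisms act continuously on $\hat X$.

The projection $\hat X\to\tilde X$ is proper and has convex fibres. It is onto, since $\mu-\mu_E$ can be lifted symmetrically in $\nu$. By Vietoris–Begle and Lemma 1, some lift $\hat x$ of $x$ is $k$-essential. Let $V$ be its varifold.

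Suppose $\delta_wV\ne0$ for all $w\in\mathcal D$. By Hahn–Banach, some smooth $Y$ has $\delta_wV(Y)\le-1$ for all $w\in\mathcal D$. Its flow $F_t$ changes the measure by $O(t)$ in $\|\cdot\|_*$. Hence $\Phi(F_t\hat y)\le\Phi(\hat y)-t/2$ for $\hat y$ near $\hat x$ and small $t\ge0$. This homotopy makes $\hat x$ null in all degrees, a contradiction.

For the index we use unstable families, as in [MN1]. Suppose $V$ has index $>k$, and put $c=m(x)$. There are diffeomorphisms $F_v$ with $F_0=\mathrm{id}$, where $v$ ranges over an arbitrarily small closed ball $B\subset\mathbb R^{k+1}$, with the following property. For $\hat y$ in a small neighbourhood $U'$ of $\hat x$, the function $v\mapsto m(F_v\hat y)$ is strictly concave, and is at most some fixed $b_0<c$ on $\partial B$.

Let $(K,K_0)\subset(U',\{m<c\})$ be a compact pair. Choose $b\in(b_0,c)$ with $m\le b$ on $K_0$, and put
$$S=\{(\hat y,v)\in K\times B:m(F_v\hat y)\le b\}.$$
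The inclusion of $(K,K_0)$ factors through $(K\times B,S)$, by $\hat y\mapsto(\hat y,0)$ followed by $(\hat y,v)\mapsto F_v\hat y$. Each fibre of $S\to K$ is either $B$ or homotopy equivalent to the $k$-sphere. By Vietoris–Begle, $H_j(K\times B,S)=0$ for $j\le k$. So $\hat x$ is $k$-null, a contradiction. ∎

## 4. Descent and regularity

Fix $x\in\tilde X$ and the following data near $x$:

- a continuous map $y\mapsto w_y$ into the positive smooth functions;
- a list $\varphi\in C^\infty(M;\mathbb R^N)$;
- a continuous function $G\ge0$.

With $e=\mu_{y'}-\mu_y$, put
$$\Psi_y(y')=e(w_y)+|e(\varphi)|^2,\qquad R(y,y')=\Psi_y(y')-G(y').$$

We say that $R$ *descends* in an open set $A\subset M$ if for each neighbourhood $U$ of $x$ there is $\gamma>0$ with the following property. Whenever $\|y-x\|<\gamma$ and $\delta>0$, there is a chain $y=y_0,\dots,y_q$ in $U$, with steps shorter than $\delta$, such that
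$$y_i=y\text{ off }\bar A,\qquad R(y,y_i)\le0,\qquad R(y,y_q)\le-\gamma .$$

The next lemma is a version of Pitts's combinatorial argument [Pi].

**Lemma 5.** *Let $A_0,\dots,A_k$ have disjoint closures, and let $R_i$ descend in $A_i$. Let $\Phi'\le\Phi$ be continuous near $x$, and put $c=\Phi(x)$. Suppose*
$$\Phi'\Big(y+\sum e_i\Big)\le\Phi(y)+\sum R_i(y,y+e_i)\tag{3}$$
*whenever $y$ and the $y+e_i$ are points of $\tilde X$ near $x$, with $e_i$ supported in $\bar A_i$. Then every neighbourhood $U$ of $x$ contains a neighbourhood $U'$ such that*
$$H_j(U',\{\Phi<c\})\to H_j(U,\{\Phi'<c\})$$
*is zero for $j\le k$.*

*Proof.* Note that $y+\sum e_i\in\tilde X$, because membership in $\tilde X$ is a local condition on $M$.

Let $K'\subset U$ be a small closed ball of radius $\rho$ about $x$. Choose $\gamma$ so that all the chains can be taken within $\rho/(2k+3)$ of $x$. Choose $U'$ within distance $\gamma$ of $x$, with $\Phi<c+\gamma/2$ on $U'$. Given a compact pair $(K,K_0)\subset(U',\{\Phi<c\})$, put
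$$c'=\max\{c-\gamma/2,\ \max_{K_0}\Phi\}<c,\qquad K_0'=K'\cap\{\Phi'\le c'\}.$$

The Čech homology of a compact pair in a normed space is the inverse limit of the singular homology of its neighbourhoods. So a class in $H_j(K,K_0)$ is represented, at any small scale $\delta$, by a piecewise linear map of a finite simplicial pair $(Q,Q_0)$ of dimension $\le k$. Its simplices have diameter $<\delta$, and its vertices $v$ go to points $y_v\in K$, with $y_v\in K_0$ for $v\in Q_0$. We may take $Q$ to be a barycentric subdivision. Its vertices then have colours in $\{0,\dots,k\}$ that are distinct on each simplex.

For $v$ of colour $i$, interpolate a descending $\delta$-chain in $A_i$ linearly. This gives a path $y_v+e_v(t)$, $t\in[0,1]$, with $e_v(0)=0$. In barycentric coordinates $\beta=(\beta_v)$, define
$$h(\beta,t)=\sum_v\beta_vy_v+\sum_ve_v\big(t\min\{1,(k+1)\beta_v\}\big).$$

As $\delta\to0$, every sequence of values of $h$ has a subsequential limit of the form $y+\sum e_i$, with $y\in K$ and $R_i(y,y+e_i)\le0$. This limit lies in $K'$. If $\beta\in Q_0$, then $y\in K_0$. If $t=1$, then some $\beta_v\ge1/(k+1)$, so some $R_i\le-\gamma$. In both cases (3) puts the limit in $K_0'$.

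Thus the class dies in every neighbourhood of $(K',K_0')$, and hence in $H_j(K',K_0')$. ∎

**Lemma 6.** *Suppose $R$ does not descend in $A$. Let $\mathcal B$ be a sufficiently small box whose list $\psi$ contains $\varphi$. Then there are points $z_l\to z\in\operatorname{int}\mathcal B$ with $\mu_z(\psi)=\mu_x(\psi)$, and weights $w_l\to w_x$, with the following properties. Put*
$$J_l(y')=e(w_l)+|e(\varphi)|^2+l^{-1}|e(\psi)|^2,\qquad e=\mu_{y'}-\mu_{z_l}.$$

1. *In $A$, the measure $\mu_{z_l}$ is the perimeter measure of $E_{z_l}$, and is $w_l$-minimal with index bounded independently of $l$. The limit $\mu_z$ is $w_x$-minimal in $A$, of index $\le N$.*
2. *If a path in $\mathcal B$ starts at $z_l$, agrees with $z_l$ off $\bar A$, and satisfies $J_l\le G$, then $J_l\ge0$ along it.*

*Proof.* Apply the failure of descent with $\gamma=l^{-3}$. We get $y_l\to x$ and $\delta_l>0$ for which there is no descending chain in $\mathcal B$. Consider the compact set
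$$\{y'\in\mathcal B:\ y'=y_l\text{ off }\bar A,\ R(y_l,y')\le0\}.$$
Let $C_l$ consist of the points that can be joined to $y_l$ by $\delta_l$-chains in this set. Then $C_l$ is compact. Let $z_l$ minimize, over $C_l$, the function
$$\hat J_l(y')=\Psi_{y_l}(y')+l^{-1}|(\mu_{y'}-\mu_{y_l})(\psi)|^2 .$$

We have $\hat J_l(z_l)\le0$ and $\Psi_{y_l}(z_l)\ge R(y_l,z_l)>-l^{-3}$. Hence $|(\mu_{z_l}-\mu_{y_l})(\psi)|\le1/l$, and a subsequence converges to a point $z$ as claimed. Expanding the squares gives $\hat J_l-\hat J_l(z_l)=J_l$, with $w_l\to w_x$ smoothly.

Since $R(y_l,\cdot)\le J_l-G$, a path as in assertion 2 stays in $C_l$. This proves assertion 2. For the same reason,
$$J_l(y')\ge0\quad\text{for all $y'$ near $z_l$ that agree with $z_l$ off }\bar A.\tag{4}$$

Write $E=E_{z_l}$. If $\mu_{z_l}\ne\mu_E$ in $A$, subtracting a small multiple of the difference violates (4). So the two measures agree in $A$, and in particular there are no atoms in $A$.

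Let $E'$ differ from $E$ only in a small ball $B_r\Subset A$, and suppose $\mu_{E'}(w_l)\le\mu_E(w_l)$. Then (4) gives
$$\mu_E(w_l)-\mu_{E'}(w_l)\le C\mu_E(\bar B_r)^2 .$$
Comparison with $E\cup B_r$ yields $\mu_E(\bar B_r)\le Cr^n+C\mu_E(\bar B_r)^2$. Hence $\mu_E(\bar B_r)\le Cr^n$ for small $r$. Since $2n\ge n+1$, (R3) applies in the metric $w_l^{2/n}g$.

Let $V_l$ be the varifold of $\partial E$. Differentiating (4) along the flow of a vector field $Y$ supported in $A$ gives $\delta_{w_l}V_l(Y)=0$ and
$$\delta^2_{w_l}V_l(Y)+2|\delta_\varphi V_l(Y)|^2+2l^{-1}|\delta_\psi V_l(Y)|^2\ge0 .$$
So $\mu_{z_l}$ is $w_l$-minimal in $A$, with index at most the length of $\psi$. By (R1), the limit is $w_x$-minimal. It satisfies $\delta^2_{w_x}V(Y)+2|\delta_\varphi V(Y)|^2\ge0$, so its index is at most $N$. ∎

**Proposition 7.** *Let $O\subset M$ be open and let $\Phi$ be continuous near $x$. Suppose $\Phi(y')-\Phi(y)\le\Psi_y(y')$ whenever $y,y'$ are near $x$ and agree outside a compact subset of $O$. If $x$ is $k$-essential for $\Phi$, then $\mu_x$ satisfies $S_I(w_x,O)$ with $I=(k+1)(N+1)$.*

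*Proof.* Group the $I$ open sets into $k+1$ unions $A_i$ of $N+1$ sets each. Replace $\varphi$ by $\sqrt{k+1}\,\varphi$, and take $G=0$. Then (3) holds with $\Phi'=\Phi$. By Lemma 5, descent fails in some $A_i$.

Apply Lemma 6 with boxes shrinking to $x$, and then (R1). This shows that $\mu_x$ is $w_x$-minimal of index $\le N$ in $A_i$. It is therefore stable in one of the $N+1$ sets. ∎

**Proof of (a).** Apply Lemma 4, Proposition 7 and (R2) with $\Phi=m$, $w_y=1$, $N=0$ and $O=M$. ∎

## 5. Multiplicity

Let $x=(E_0,\mu_0)$, where $\mu_0$ is a minimal cycle, and put $c=m(x)$. The function $\chi_{E_0}$ is locally constant off $\operatorname{spt}\mu_0$. So across a given component it jumps either everywhere or nowhere.

Suppose a component $\Sigma$ of multiplicity $\theta$ violates (b). Then one of the following holds:

- (i) $\theta=1$ and $\chi_{E_0}$ does not jump across $\Sigma$;
- (ii) $\theta\ge2$ and $\lambda_1(\Sigma)<0$;
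- (iii) $\theta\ge2$, $\Sigma$ is compact and $\lambda_1(\Sigma)>0$.

Fix $k$. We show that $x$ is $k$-null.

Fix $p\in\Sigma$ and Fermi coordinates $(q,t)$ near $p$. Let $\Delta_r\subset\Sigma$ be the disc of radius $r$ about $p$, and put $Q_r=\Delta_r\times(-r,r)$. On a small closed disc about $p$, choose $u_0>0$ with $\mathcal Lu_0<0$. In case (iii), take $u_0$ to be the first eigenfunction on all of $\Sigma$.

Fix $\tau_0>0$ such that the mean curvature of the graph of $\tau u_0$ has positive $\tau$-derivative for $|\tau|\le\tau_0$. Choose $r$ so small that:

- $Q_{4r}$ lies in $\{|t|<\tau_0u_0/2\}$ and meets $\operatorname{spt}\mu_0$ only in $\Delta_{4r}$;
- in case (iii), the tube of radius $4r$ about $\Sigma$ lies in $\{|t|<\tau_0u_0/2\}$ and meets $\operatorname{spt}\mu_0$ only in $\Sigma$;
- in case (ii), $\lambda_1(\Sigma\setminus\bar\Delta_r)<0$.

The last condition can be met because points have zero capacity when $n\ge2$.

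Take $\zeta\in C_c^\infty(Q_r;[0,1])$ equal to $1$ on $Q_{r/2}$. Let $\mathcal C$ be the closed unit ball of $C^{3,1}(\bar\Delta_r)$. Define the *thickness*
$$D(y)=\min_{f\in\mathcal C}\int\zeta\,(t-f(q))^2\,d\mu_y .$$
It is Lipschitz for $\|\cdot\|_*$, and it depends only on $\mu_y\llcorner Q_r$.

We will show that enlarging $\{m<c\}$ to $\{m<c+sD\}$ is both zero and injective on local homology. The first step uses a form of the catenoid estimate of [KMN].

**Lemma 8.** *For every $s>0$, every neighbourhood $U$ of $x$ contains a neighbourhood $U'$ such that $H_j(U',\{m<c\})\to H_j(U,\{m<c+sD\})$ is zero for $j\le k$.*

*Proof.* Choose cylinders $A_0,\dots,A_k\subset Q_{r/2}$, centred on $\Sigma$, with disjoint closures. Define $D_i$ like $D$, using a cutoff $\zeta_i\in C^\infty_c(A_i;[0,1])$ equal to $1$ near the centre of $A_i$. Then $D\ge\sum D_i$. So (3) holds with
$$\Phi=m,\qquad\Phi'=m-sD,\qquad R_i(y,y')=m(y')-m(y)-sD_i(y').$$
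By Lemma 5, it suffices to show that each $R_i$ descends in $A_i$.

Suppose not. Apply Lemma 6 with a small box whose list contains a nonnegative function vanishing exactly on $\operatorname{spt}\mu_0$. Then $\mu_z$ is an integer multiple of $\Sigma$ in $A_i$. Since the box is small, $z=x$ in $A_i$.

By (R1), there is a disc $\Delta\subset\Sigma$, near which $\zeta_i=1$, over which $\partial E_{z_l}$ consists of $\theta$ disjoint graphs tending smoothly to $0$. If $\theta=1$, then $\chi_{E_0}$ jumps across $\Sigma$, contrary to (i). So $\theta\ge2$.

Let $u_1<u_2$ be the two lowest graphs, and put $v=u_2-u_1$. Let $d_l\to0$ be the value of $v$ at the centre of $\Delta$. The function $v$ solves a linear elliptic equation with uniformly controlled coefficients. After shrinking $\Delta$, Harnack's inequality and interior estimates give
$$v\ge d_l/C,\qquad v+|\nabla v|\le Cd_l .$$

Given $\varepsilon>0$, choose $\xi\in C_c^\infty(\frac12\Delta;[0,1])$, equal to $1$ on a smaller disc $\Delta'$, with $\|\xi\|_{H^1}\le\varepsilon$. Move the second sheet to $u_2-\tau\xi v$, for $\tau\in[0,1]$. Move the set with it, and keep the sum of the sheet measures as the measure.

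Since $u_2$ is critical for the $w_l$-weighted area, along this path
$$J_l\le C\|\xi v\|_{H^1}^2\le C\varepsilon^2d_l^2 .$$
Over $\Delta\setminus\frac12\Delta$ the sheets do not move, and $(u_1-f)^2+(u_2-f)^2\ge v^2/2$ for every $f$. So $D_i\ge d_l^2/C$ along the path. The constants do not depend on $\varepsilon$ or $l$. Fix $\varepsilon$ so small that $J_l\le sD_i$.

At $\tau=1$ the two sheets coincide over $\Delta'$, and the set has no boundary there. Let $\varsigma_l$ be their measure over $\Delta'$. Continue the path by subtracting $\tau\varsigma_l$, for $0\le\tau\le\tau_1$.

The first part of the path stays within $o(1)$ of $z\in\operatorname{int}\mathcal B$. So for a small $\tau_1>0$ independent of $l$, the whole path stays in $\mathcal B$. On the second part the lower bound for $D_i$ persists. For large $l$, the function $J_l$ decreases there at a rate bounded below independently of $l$.

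Since $d_l\to0$, the path ends with $J_l<0$. This contradicts assertion 2 of Lemma 6. ∎

Now fix a small box $\mathcal B$ at $x$ whose list $\psi$ contains a nonnegative function vanishing exactly on $\operatorname{spt}\mu_0$. Let $\chi_0$ be a smooth $[0,1]$-valued cutoff, supported in the open unit ball and equal to $1$ near $0$. For $\rho\in(0,1)$ and $\eta>0$, put
$$\chi_\rho(y)=\chi_0\big((\mu_y-\mu_0)(\psi)/\rho\big),\qquad\Theta_{\rho,\eta}=\chi_\rho\,(D-\eta)^+$$
on $\mathcal B$, and extend both functions by zero.

**Lemma 9.** *There are $\rho,s>0$ such that, for all $\eta>0$ and $\sigma\in[0,s]$, no point of $\operatorname{spt}\Theta_{\rho,\eta}$ is $k$-essential for $m-\sigma\Theta_{\rho,\eta}$.*

*Proof.* Otherwise take $\rho_l\to0$, then $s_l\to0$ sufficiently fast in terms of $\rho_l$, and essential points $(E_l,\mu_l)$. These points satisfy $D>0$. We will show that $D=0$ at them for large $l$.

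*Step 1: convergence.* The Lipschitz constant of $\Theta_{\rho,\eta}$ is bounded independently of $\eta$. By Lemma 4, there are varifolds $V_l$ of weight $\mu_l$ with $\delta_{\tilde w_l}V_l=0$, where $\tilde w_l\to1$ in $C^{3,1}$.

Modifications in $O=M\setminus\bar Q_r$ do not change $D$. Expand $\chi_0$ to second order and apply Proposition 7. This gives $S_I(w_l,O)$, with $I$ independent of $l$ and $w_l\to1$ smoothly.

A subsequential limit of $V_l$ is stationary and supported in $\operatorname{spt}\mu_0$. By the constancy theorem and (R1), it has constant integer multiplicity on $\Sigma$. This multiplicity is $\theta$, because $\mathcal B$ is small. So over compact subsets of the connected manifold $\Sigma'=\Sigma\setminus(\bar\Delta_r\cup\mathcal Y)$, the measure $\mu_l$ consists locally of $\theta$ ordered $w_l$-minimal graphs tending to $0$.

*Step 2: in cases (i) and (ii), the graphs coincide.* In case (i) there is only one graph. In case (ii), let $v_l\ge0$ be the distance between the outermost graphs. It is a well-defined function even if $\Sigma$ is one-sided. It solves a linear equation converging to $\mathcal Lv=0$.

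Suppose $v_l$ is positive at a fixed base point for infinitely many $l$. Normalizing and using Harnack's inequality gives a positive solution of $\mathcal Lv=0$ on $\Sigma'$. Then $\lambda_1(\Sigma\setminus\bar\Delta_r)=\lambda_1(\Sigma')\ge0$, a contradiction. By the strong maximum principle, $v_l$ therefore vanishes on any given compact subset of $\Sigma'$ for large $l$.

*Step 3: $\mu_l$ lies on one graph in $Q_r$.* In cases (i) and (ii), let $Q=Q_{r'}$, where $r'\in(2r,3r)$ is chosen with $\partial Q\cap\mathcal Y=\emptyset$. Near $\partial Q$, the support of $\mu_l$ is a single graph. Let $f_l$ be the small $\tilde w_l$-minimal graph over $\Delta_{r'}$ with the same boundary values.

In case (iii), let $Q$ be the tube about $\Sigma$ of such a radius $r'$, passing to the double cover if $\Sigma$ is one-sided. Then $\operatorname{spt}\mu_l$ misses $\partial Q$. Let $f_l$ be the small closed $\tilde w_l$-minimal graph.

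In all cases $\mathcal L$ is invertible, with Dirichlet conditions in (i) and (ii), because $u_0>0$ and $\mathcal Lu_0<0$. So $f_l$ exists by the implicit function theorem. By Schauder estimates, $f_l\to0$ in $C^{4,\alpha}$. In particular $f_l\in\mathcal C$ for large $l$.

We apply the maximum principle for varifolds (cf. [SW]). The graphs $f_l+\tau u_0$ foliate $Q$. Let $\mathbf n=\nabla\tau/|\nabla\tau|$. For large $l$, the weighted mean curvature $H=\operatorname{div}\mathbf n+\partial_{\mathbf n}\log\tilde w_l$ has the sign of $\tau$.

Fix $\tau_1>0$, and put $\gamma(\tau)=((\tau-\tau_1)^+)^2e^{K\tau}$. The field $\gamma(\tau)\mathbf n$ on $Q$ vanishes near $\partial Q\cap\operatorname{spt}\mu_l$, so it is an admissible test field. Let $\beta$ be the sine of the angle between a hyperplane and the leaf. Then
$$0\ge\int_Q\tilde w_l\,\big(\gamma'|\nabla\tau|\beta^2-C\gamma\beta+\gamma H\big)\,dV_l .$$
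We have $\gamma'\ge K\gamma$, and $H$ has a positive lower bound on $\{\tau\ge\tau_1\}$. For large $K$, the integrand is therefore positive where $\tau>\tau_1$.

Hence $\mu_l(Q\cap\{\tau>0\})=0$, and the same holds for $\{\tau<0\}$. So $\mu_l\llcorner Q_r$ is supported on the graph of $f_l$. This gives $D=0$, a contradiction. ∎

**Proof of (b).** Given a neighbourhood $U$ of $x$, choose $\mathcal B\subset U$, and take $\rho,s$ from Lemma 9. Apply Lemma 8 to the interior $U_1$ of $\{\chi_\rho=1\}$, obtaining $U'$.

Let $\alpha\in H_j(U',\{m<c\})$ with $j\le k$. It dies in $H_j(U_1,\{m<c+sD\})$. Since supports are compact, it dies in $H_j(U,\{m<c+s\Theta_{\rho,\eta}\})$ for some $\eta>0$. By Lemmas 9 and 2, it already dies in $H_j(U,\{m<c\})$. So $x$ is $k$-null. ∎

## 6. Smooth boundaries

We prove (c). Let $x=(E_0,\mu_{E_0})$, where $\Sigma=\partial E_0$ is smooth and minimal, of area $c$. Let $e=(e_1,\dots,e_N)$ be orthonormal eigenfunctions for all the nonpositive eigenvalues of $-\mathcal L$. Thus $N=\operatorname{ind}\Sigma+\operatorname{nul}\Sigma$. There are $\Lambda,\kappa>0$ such that
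$$-\tfrac12\int u\,\mathcal Lu+\Lambda\Big|\int ue\Big|^2\ge2\kappa\|u\|_{L^1}^2+\kappa\|u\|_{H^1}^2 .\tag{5}$$

Extend the outer normal $\nu$ to a smooth field $Y$ with $|Y|\le1$, and put $C_0=\sup|\operatorname{div}Y|$. Then
$$P(E)\ge\int_E\operatorname{div}Y\ge c-C_0|E\triangle E_0|.\tag{6}$$

Choose $\eta\in C^\infty(M;\mathbb R^N)$ with $\eta=0$ and $\partial_\nu\eta=e$ on $\Sigma$, and with $h=\sup|\eta|$ so small that $\Lambda C_0^2h^2<\kappa$. Put $\pi(y)=\mu_y(\eta)$.

**Step 1: near $x$, the conditions $\pi=0$ and $m\le c$ hold only at $x$.** This is a form of White's minimax property [Wh]. We use the selection principle of [CL], as in [IM, MN2].

Let $p(E)=\int_E\operatorname{div}(\eta Y)\in\mathbb R^N$. We claim that, for $E$ near $E_0$ in $L^1$,
$$\mathcal I(E):=P(E)+\Lambda|p(E)|^2-\kappa|E\triangle E_0|^2\ge c.\tag{7}$$

Otherwise there are $E_l\to E_0$ with $\mathcal I(E_l)<c$. Let $E_l'$ minimize
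$$\mathcal I(E)+K\big(|E\triangle E_0|-|E_l\triangle E_0|\big)^+.$$
If $K$ is large, then $E_l'\to E_0$ by (6). All terms except the perimeter are Lipschitz in $L^1$. So by (R3), $\partial E_l'$ is a graph over $\Sigma$ tending to $0$ in $C^1$. Taylor expansion and (5) give $\mathcal I(E_l')\ge c$. This contradicts $\mathcal I(E_l')\le\mathcal I(E_l)<c$, and proves (7).

Now let $y=(E,\mu)$ be near $x$, with $\pi(y)=0$ and $m(y)\le c$. The measure $\mu-(Y\cdot\nu_E)\mu_E$ is positive. By (6), its mass is at most $C_0|E\triangle E_0|$. Integrating $\eta$ against it gives $|p(E)|\le hC_0|E\triangle E_0|$. Then (7) forces $E=E_0$, and hence $y=x$.

Fix a closed ball $\mathcal B$ about $x$ on which this conclusion holds. By compactness, the sets
$$\mathcal N_r=\{y\in\mathcal B:\ |\pi(y)|\le r,\ m(y)\le c+r\}$$
form a neighbourhood basis at $x$.

**Step 2: the reduction.** The linear map $(u,\lambda)\mapsto(-\mathcal Lu+\lambda\cdot e,\ \int ue)$ is invertible. So for each small $v\in\mathbb R^N$ there is a unique small pair $(u,\lambda(v))$ such that the graph of $u$ is $(1+\lambda(v)\cdot\eta)$-minimal and has $\pi=v$.

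Let $x_v$ be the corresponding point near $x$. The reduction in (c) is $f(v)=m(x_v)$. It satisfies $\nabla f=-\lambda$, and its Hessian at $0$ has the chosen eigenvalues.

**Step 3: the fibres of $\pi$.** Fix a small $r$, and let $|v|\le r/2$. For large $K$, consider $\Phi=m+K|\pi-v|^2$ on $\mathcal B$. Then $\{\Phi\le c+r\}\subset\mathcal N_r\subset\operatorname{int}\mathcal B$, and $\min\Phi\le f(v)<c+r$.

Let $y\in\mathcal N_r$ be essential for $\Phi$ in some degree, and put $\lambda=2K(\pi(y)-v)$. Lemma 4 gives a varifold $V$ of weight $\mu_y$ with $\delta_{1+\lambda\cdot\eta}V=0$. This varifold comes from a lift of $y$ to $\hat X$. The point $x$ has only one lift, so $V$ tends to the varifold of $\Sigma$ as $r\to0$.

Test with extensions $Y_i$ of $e_i\nu$. Since $\delta_1V(Y_i)\to0$ and $\delta_{\eta_j}V(Y_i)\to\delta_{ij}$, we get $\lambda\to0$ as $r\to0$, uniformly in $K$ and $v$.

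By Proposition 7 and (R2), $\mu_y$ is $(1+\lambda\cdot\eta)$-minimal. By Allard's theorem it is a small smooth graph. Hence $y=x_{v'}$, where $v'$ is a critical point of $f+K|\cdot-v|^2$. For large $K$, this function is strictly convex on $\{|v'|\le r\}$.

So $\Phi$ has at most one essential point in $\mathcal N_r$. Minimizers are $0$-essential. The minimizer of $\Phi$ is therefore unique, it is the only essential point, and
$$\min\Phi=\min_{|v'|\le r}\big(f(v')+K|v'-v|^2\big).$$

By (2), the inclusions among the sets $\{\Phi<b\}$, for $\min\Phi<b\le c+r$, are homology isomorphisms. By continuity of Čech homology, each set $\{\Phi\le b\}$ with $\min\Phi\le b<c+r$ has the homology of the minimum set, which is a point.

Let $K\to\infty$. For $b<c+r$, the set $\mathcal B\cap\{\pi=v,\ m\le b\}$ is then empty if $b<f(v)$, and acyclic otherwise.

**Step 4: conclusion.** Let $\rho\le r/2$ and $b<c$. By Vietoris–Begle,
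$$\pi:(\mathcal N_\rho,\ \mathcal N_\rho\cap\{m\le b\})\to(\bar B_\rho,\ \bar B_\rho\cap\{f\le b\})$$
is a homology isomorphism. So $x$ has the type numbers of $f$ at $0$.

These vanish for $j>N$. They vanish for $j<\operatorname{ind}\Sigma$ by (a). If $\Sigma$ is nondegenerate, then $0$ is a strict local maximum of $f$, so $t_N=1$. ∎

## 7. The Morse inequalities

Write $X^a=\{m<a\}\subset X$.

**Proposition 10.** *There are isomorphisms $H_j(X^a)\cong H_j^{\rm sing}(\mathcal Z^a)$, natural in $a$. For $a'<a$, the map $H_j(X^{a'})\to H_j(X^a)$ has finite rank.*

*Proof.* Let $Z_b$ be the set of boundaries of mass $\le b$. It is compact in the flat topology. The projection $\{m\le b\}\to Z_b$ has convex fibres, so $H_j(X^a)=\varinjlim_{b<a}H_j(Z_b)$. We first prove the following.

**(LC)** *Given $b,\varepsilon>0$, there is $\delta>0$ such that every $\mathbf F$-continuous sphere in $Z_b$ of flat diameter $<\delta$ bounds an $\mathbf F$-continuous ball in $Z_{b+\varepsilon}$ of flat diameter $<\varepsilon$.*

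By compactness, it suffices to treat spheres $\{\partial E_z\}$ with all $E_z$ close in $L^1$ to a fixed set $E$. The required closeness may depend on $E$.

By [MN2, §3], an $\mathbf F$-continuous map of a finite complex can be deformed, by an arbitrarily $\mathbf F$-small homotopy, to a mass-continuous map. So assume the sphere is mass-continuous. By separability, $\mu_E$ and all the $\mu_{E_z}$ are then absolutely continuous with respect to one finite nonatomic measure.

Embed $M$ in Euclidean space. Almost every height function $f$ is Morse. By Fubini's theorem applied to pairs of points, for almost every $f$ all level sets are null for a given finite nonatomic measure. Fix such an $f_0$ for $\mu_E$. For the given sphere, take such an $f$ as close to $f_0$ as we like. Put
$$E_{z,t}=(E\cap\{f<t\})\cup(E_z\cap\{f\ge t\}),\qquad G_z=E_z\triangle E.$$
As $t$ increases, this contracts the sphere to $E$ without increasing the $L^1$ distance to $E$. With $\mathbf n=\nabla f/|\nabla f|$, we have
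$$P(E_{z,t})=\mu_E\{f<t\}+\mu_{E_z}\{f>t\}+\mathcal H^n(G_z\cap\{f=t\}),$$
$$\int_{G_z\cap\{f=t\}}Y\cdot\mathbf n=\int_{G_z\cap\{f<t\}}\operatorname{div}Y+\int_{\{f<t\}}Y\cdot D\chi_{G_z}.$$

Here $|D\chi_{G_z}|\le\mu_E+\mu_{E_z}$, and the level sets have uniformly small area near the critical points of $f$. Take $Y=\mathbf n$ away from those points. The two formulas show that $P(E_{z,t})$ is continuous in $(z,t)$. Flat continuity together with continuity of mass gives $\mathbf F$-continuity.

Next, cut $Y$ off so that it vanishes on $\{f\le t-\rho\}$. For any $\varepsilon'>0$, this gives
$$P(E_{z,t})-P(E_z)\le\mu_E\{f<t-\rho\}-\mu_{E_z}\{f<t-\rho\}+2\mu_E\{t-\rho\le f\le t\}+C_{\rho,\varepsilon'}|G_z|+\varepsilon' .$$
Choose $\rho$ so that the third term is uniformly small for $f$ near $f_0$. By lower semicontinuity, the difference of the first two terms has nonpositive upper limit as $E_z\to E$ and $f\to f_0$, uniformly in $t$. This proves (LC).

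The rest is the classical comparison of singular and Vietoris homology. Let $\mathcal R_\delta$ be the complex of finite subsets of $Z_b$ of flat diameter $<\delta$. Then $H_j(Z_b)=\varprojlim_\delta H_j(\mathcal R_\delta)$. Subdividing and recording vertices defines a map $H_j^{\rm sing}(Z_b,\mathbf F)\to H_j(Z_b)$.

By (LC) and induction over skeleta, for small $\delta$ the $(j+1)$-skeleton of $\mathcal R_\delta$ has an $\mathbf F$-continuous realization that fixes the vertices. Its simplices have arbitrarily small flat diameter and mass excess. Also by (LC), any two sufficiently fine realizations of a $j$-complex are homotopic in $Z_{b+\varepsilon}$.

This defines a map $H_j(Z_b)\to H_j^{\rm sing}(Z_{b+\varepsilon},\mathbf F)$. Both composites are induced by inclusion, so the direct limits over $b<a$ agree.

Finally, this last map factors through $H_j(\mathcal R_{\delta/3})\to H_j(\mathcal R_\delta)$. Moving vertices to a finite $\delta/3$-net shows that it has finite rank. ∎

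**Proof of (d).** Suppose $X^a$ contains only finitely many $k$-essential points. This holds if $c_0(a),\dots,c_k(a)$ are finite. Let their levels be $0=a_1<\dots<a_q$, and put $a_{q+1}=a$. We claim that, for $j\le k$,
$$\dim H_j(X^{a_{i+1}},X^{a_i})\le\sum_{m(x)=a_i}t_j(x),\qquad\text{with equality if }j<k.\tag{8}$$

Put $c=a_i$ and $F=\{m=c\}$. For compact $A\subset F$, consider the inverse system $\mathcal P_j(A)=\{H_j(U,X^c)\}_{U\supset A}$ as a pro-vector space. Its *stable rank*, $\sup_U\inf_{U'}\operatorname{rank}$, is an additive isomorphism invariant.

Let $A$ be the finite set of $k$-essential points in $F$. Let $A_1$ be any closed neighbourhood of $A$ in $F$, and put $A_2=\overline{F\setminus A_1}$. By Lemma 1, $\mathcal P_j(A_2)$ and $\mathcal P_j(A_1\cap A_2)$ vanish for $j\le k$. By Mayer–Vietoris, $\mathcal P_j(A_1)\cong\mathcal P_j(F)$. Shrinking $A_1$ to $A$ gives
$$\mathcal P_j(F)\cong\bigoplus_{x\in A}\mathcal P_j(\{x\}).$$
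So the right side of (8) is the stable rank of the system $\{H_j(X^{c+\varepsilon},X^c)\}_{\varepsilon>0}$.

By (2), for small $\varepsilon$ each group of this system maps onto $H_j(X^{a_{i+1}},X^c)$ when $j\le k$. The map is an isomorphism when $j<k$. This proves (8).

Both $\dim H_j$ and the alternating sum $\sum_{j\le k}(-1)^{k-j}\dim H_j$ are subadditive over triples. Summing (8) over $i$ and using Proposition 10 gives the finiteness of $b_j(a)$ for $j\le k$, and inequality (1).

Now suppose there are finitely many minimal cycles of mass $<a$ and index $\le k+1$. Each of them dominates only finitely many boundaries. By (a), $X^a$ contains finitely many $(k+1)$-essential points. So (8), applied with $k+1$ in place of $k$, is an equality for $j\le k$.

By (2), $H_j(X^{b'})\to H_j(X^b)$ is onto when $b\le a$ and $b'$ is slightly less than $b$. By Proposition 10, all the groups $H_j(X^b)$ with $j\le k$ and $b\le a$ are therefore finite-dimensional. So the left side of (8) is finite, and $c_j(a)<\infty$ for $j\le k$. ∎

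**Proof of Corollary 1.** For a bumpy metric, no compact component has $\lambda_1=0$, since its two-sided cover would be degenerate. Parts (a)–(c) now give the formula for $c_j(a)$. Singular minimal cycles of finite index do not exist if $n+1\le7$. They are locally stable, so by [LW] they do not exist for generic metrics when $n+1=8$.

It remains to see that $c_j(a)$ is finite in these cases. An infinite sequence of distinct minimal boundaries of bounded area and index has a smooth subsequential limit, by (R1). Steps 2 and 3 of Lemma 9 show that the limit has multiplicity one. Allard's theorem then contradicts nondegeneracy. ∎

**Proof of Corollary 2.** Use $\mathbb Z_2$ coefficients, and let $\bar\lambda$ generate the first cohomology of the space of boundaries. By definition [MN2], $\omega_k$ is the infimum of those $a$ for which some class in $H_k^{\rm sing}(\mathcal Z^a)\cong H_k(X^a)$ pairs nontrivially with $\bar\lambda^k$.

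Suppose every point at level $c=\omega_k$ is $k$-null. By Lemma 1, the map $H_k(X^{c+\varepsilon},X^c)\to H_k(X^{c+1},X^c)$ is zero for small $\varepsilon$. So a class in $H_k(X^{c+\varepsilon})$ that detects $\bar\lambda^k$ is homologous to a class in $X^c$. Since supports are compact, that class comes from some $X^b$ with $b<c$. This contradicts the definition of $\omega_k$.

Hence the level $\omega_k$ contains a $k$-essential point, and (a) and (b) apply to it. If $\mathrm{Ric}>0$, every component has $\lambda_1<0$: test with cutoffs of the constant function $1$, using that the singular set has zero capacity. So no component is exceptional. ∎
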